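\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}

\def\M{{\cal M}}
\def\N{{\cal N}}
\def\A{{\cal A}}
\def\PP{{\cal P}}
\def\VV{{\cal V}}
\def\ho{{\cal O}}
\def\um{{\cal U}_{\cal M}}
\def\un{{\cal U}_{\cal N}}
\def\cc{{\bf c}}
\def\Tr{{\rm Tr}}
\def\tr{{\rm tr}}
\def\Gr{{\rm Gr}}
\def\Ad{{\rm Ad}\,}
\def\dist{{\rm dist}}

\begin{document}

\title{Cross sections and topological type of homogeneous spaces of finite von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\M$ be a diffuse finite von Neumann algebra with separable predual, and let $\N\ne\M$ be a von Neumann subalgebra. We determine the topological type of the homogeneous space $\ho=\um/\un$ with the quotient Finsler metric of a $p$-norm. It is homeomorphic to $\ell^2\times\prod_i\Gr_{n_i}$, where the $n_i$ are the sizes of the matrix summands of $\N$ and $\Gr_n$ is the Grassmannian of $n$-planes in $\ell^2$. The map $\um\to\ho$ has a continuous cross section if and only if $\N$ is diffuse, and in that case it has a H\"older cross section, with exponent and constant independent of the algebras. This removes the trace scaling hypothesis from the cross section theorem of Popa and Takesaki. The group $\um$ is a H\"older retract of $L^2(\M)$ and is homeomorphic to $\ell^2$. Our H\"older exponent has the optimal order $1/p$, and for $p\ge2$ Lipschitz sections need not exist. As an application, the group of approximately inner automorphisms of a II$_1$ factor is homeomorphic to $\ell^2$ if the factor has property $\Gamma$, and to the projective space of $\ell^2$ otherwise.
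\end{abstract}

\section{Introduction}

This paper deals with the homogeneous spaces $\ho=\um/\un$, where $\N\subset\M$ are finite von Neumann algebras with separable predual and $\un\subset\um$ are their unitary groups. Each $p$-norm of the trace gives a Finsler metric on $\ho$. Andruchow, Chiumiento and Larotonda \cite{acl} proved that the associated rectifiable distance is complete, and that it metrizes the quotient of the strong operator topology. The charts and local cross sections of $\ho$, however, belong to the uniform topology. They do not tell whether the metric space $\ho$ is a manifold, or whether $\pi:\um\to\ho$ is a fibre bundle for the metric topologies. We answer both questions for every subalgebra $\N$ of a diffuse algebra $\M$.

These questions go back to Popa and Takesaki \cite{pt}. They showed that $\un$ is contractible, and that $\pi$ has a continuous cross section, if $\N$ is a II$_1$ factor such that $\N\,\bar\otimes\,{\cal B}(\ell^2)$ has a trace scaling flow. Their theorem was applied to $\ho$, under the same hypothesis, in \cite[Section 2]{al}. Ozawa \cite{ozawa} treated strongly stable algebras of arbitrary type, and proved that their groups of approximately inner automorphisms are contractible. For general II$_1$ factors, Farah and Vaccaro \cite{fv} obtained continuous selections of unitaries over spaces of dimension at most one, and Jekel \cite{jekel} proved that the unitary group is always contractible. In the commutative diffuse case $\um$ is homeomorphic to $\ell^2$ by a theorem of Bessaga and Pe{\l}czy\'nski \cite{bp}; see also \cite{pxy} on uniform retractions onto measure algebras.

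Our main result (Theorem \ref{section}) states that if $\N$ has no minimal projections, then $\pi$ has a global cross section which is H\"older continuous, and $\un$ is a H\"older retract of $L^2(\N)$. The exponent and the constant do not depend on $\N$ or $\M$. The exponent has order $1/p$ for large $p$, and this order cannot be improved (Corollary \ref{nolip}). A continuous cross section exists even when $\um$ is replaced by an arbitrary Polish group containing $\un$ (Corollary \ref{polish}).

From this we obtain the topological type of $\ho$ (Theorem \ref{type}). If $\M$ is diffuse, $\N\ne\M$, and $\bigoplus_{i\in I}M_{n_i}$ is the atomic part of $\N$, then there are homeomorphisms
$$
\um\cong\ell^2,\qquad \um/\un\cong\ell^2\times\prod_{i\in I}\Gr_{n_i}.
$$
The space $\ho$ is a manifold exactly when $I$ is finite, and $\pi$ has a global cross section exactly when $I$ is empty. We also find the topological type of the group of approximately inner automorphisms of any II$_1$ factor with separable predual (Theorem \ref{gamma}). It is contractible precisely when the factor has property $\Gamma$.

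The obvious way to produce a unitary from an operator is to take its polar part, which is discontinuous at operators with a kernel. We remove the kernel by a small perturbation and iterate. The idea of regularizing spectral measures with the almost free elements given by Popa's theorem \cite{popa}, and then correcting by successive approximations, is due to Jekel \cite{jekel}. An element can be made almost free only from a compact set of data, while $\ho$ is not even locally compact. The new step is a perturbation which depends on the point in a Lipschitz way and is almost free from that point, with bounds polynomial in the precision.

The contents are arranged in the following way. Section \ref{s2} fixes the notation and states the results from infinite dimensional topology that we need. Section \ref{s3} constructs the perturbations. In Section \ref{s4} we build the cross sections and retractions and discuss their regularity. Section \ref{s5} contains the topological classification, and ends with examples, which include the automorphism groups.

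\section{Definitions and background}\label{s2}

The letters $\M$ and $\N$ always denote von Neumann algebras with separable predual and a faithful normal tracial state $\tau$, and subalgebras contain the unit. An algebra is \textit{diffuse} if it has no minimal projections. We write $\|x\|_p=\tau(|x|^p)^{1/p}$ for $1<p<\infty$, and $\|x\|$ for the operator norm. If $\|x\|\le2$, then
\begin{equation}\label{pnorms}
\|x\|_2\le\|x\|_p\le2\|x\|_2^{2/p}\quad(p\ge2),\qquad
\|x\|_p\le\|x\|_2\le2\|x\|_p^{p/2}\quad(p\le2).
\end{equation}
Thus all the $p$-norms give $\um$ the same topology, the strong operator topology. This is the topology used on $\um$ throughout.

\subsection{Quotient metrics}

Let $\N\subset\M$, and let $\pi:\um\to\ho=\um/\un$ be the quotient map. The rectifiable distance $d_p$ of $\um$ satisfies $\|u-v\|_p\le d_p(u,v)\le\frac{\pi}{2}\|u-v\|_p$, as one sees with the curve $u\exp(t\log(u^*v))$. By \cite[Section 4]{acl}, the rectifiable distance $d_{\ho,p}$ of the quotient Finsler metric is the $d_p$-distance between cosets, it is complete, and it induces the quotient topology. Hence it is equivalent, within a factor $\pi/2$, to
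$$
\rho_p(\pi(u),\pi(v))=\inf\{\|u-vw\|_p: w\in\un\},
$$
and we state our estimates in terms of $\rho_p$. A \textit{cross section} is a map $\sigma:\ho\to\um$ such that $\pi\circ\sigma={\rm id}$.

\subsection{Columns over $\N$}

Let $\A={\cal B}(\ell^2)\,\bar\otimes\,\N$ with its usual semifinite trace $\Tr$. Put $e=e_{11}\otimes1$ and identify $e\A e$ with $\N$. The elements of $L^2(\A)e$ are columns with entries in $L^2(\N)$. Consider
$$
\VV=\{v\in\A e: v^*v=e\},\qquad \PP=\{vv^*:v\in\VV\}.
$$
Equivalent finite projections are unitarily equivalent, so every $y\in L^2(\A)e$ can be written as $y=v|y|$, with $v\in\VV$ and $|y|\in L^2(\N)$. If $y\in L^2(\N)$ we can take $v\in\un$. For $R,\eta>0$ we define the \textit{defect}, the \textit{truncation} and the \textit{counting function}
$$
D(y)=\|\,|y|-1\|_2,\qquad [y]_R=v\min(|y|,R),\qquad n_\eta(y)=\tau(1_{[0,\eta]}(|y|)).
$$
Note that $qy=y$ implies $q[y]_R=[y]_R$ for a projection $q$, and that $[yw]_R=[y]_Rw$ for $w\in\un$.

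\begin{lem}\label{basic}
The maps $D$ and $[\,\cdot\,]_R$ are $1$-Lipschitz on $L^2(\A)e$. Moreover, if $y,y'\in L^2(\A)e$ and $\theta\ge0$, then
\begin{equation}\label{count}
n_\eta(y)\le n_{\eta+\theta}(y')+\tau(1_{(\theta,\infty)}(|y-y'|)).
\end{equation}
\end{lem}
\begin{proof}
For $w\in\VV$ we have ${\rm Re}\,\Tr(w^*y)\le\tau(|y|)$, with equality for $w=v$. So $D$ is the distance to $\VV$. If $z\in\A e$ and $\|z\|\le R$, then ${\rm Re}\,\Tr((y-[y]_R)^*z)\le R\,\tau((|y|-R)_+)$, with equality for $z=[y]_R$. So $[\,\cdot\,]_R$ is the nearest point projection onto a closed convex subset of a Hilbert space.

For the inequality, let $f=1_{[0,\eta]}(|y|)\wedge1_{[0,\theta]}(|y-y'|)$. Then $\|y'f\|\le\eta+\theta$. Hence $f\wedge1_{(\eta+\theta,\infty)}(|y'|)=0$, and $\tau(f)\le n_{\eta+\theta}(y')$. On the other hand $\tau(f)\ge n_\eta(y)-\tau(1_{(\theta,\infty)}(|y-y'|))$.
\end{proof}

\subsection{Hilbert manifolds}

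An \textit{$\ell^2$-manifold} is a separable metrizable space locally homeomorphic to $\ell^2$, and ANR stands for absolute neighborhood retract. Retracts of open subsets of a Hilbert space are ANR's, and being an ANR is a local property \cite{hanner}.

\begin{rem}\label{top}
We use the following theorems about separable, completely metrizable spaces.
\begin{enumerate}
\item (Toru\'nczyk \cite{tor}) An ANR $Y$ is an $\ell^2$-manifold if, for all continuous maps $f_n:[0,1]^n\to Y$ $(n\ge1)$ and every open cover ${\cal W}$ of $Y$, there are continuous maps $g_n$, ${\cal W}$-close to $f_n$, whose images form a discrete family.
\item (Henderson \cite{hen}) Homotopy equivalent $\ell^2$-manifolds are homeomorphic.
\item (Dobrowolski and Toru\'nczyk \cite{dt}) A topological group which is an ANR is either a finite dimensional Lie group or an $\ell^2$-manifold.
\item (Hanner \cite[Theorem 7.2]{hanner}) Fix a compatible metric on $Y$. Suppose that for each $\epsilon>0$ the identity of $Y$ is homotopic, with tracks of diameter less than $\epsilon$, to a map which factors through an ANR. Then $Y$ is an ANR.
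\end{enumerate}
\end{rem}

We write $\Gr_n$ for the $\ell^2$-manifold of $n$-dimensional subspaces of the complex space $\ell^2$. It is a classifying space for $U(n)$.

\section{Gaussian perturbations in $\N$}\label{s3}

In this section $\N$ is diffuse. Let $\N=\int_\Omega^\oplus\N_\omega\,d\omega$ be its central decomposition. Each $\N_\omega$ is a II$_1$ factor or a matrix algebra, and the set $\Omega_n$ where $\N_\omega=M_n$ has no atoms. We enlarge the fibres as follows.

If $\N_\omega$ is a II$_1$ factor, let $\tilde\N_\omega=\N_\omega*L(\mathbb F_\infty)$, and let $\cc_0,\cc_1,\dots$ be $*$-free circular elements of variance one in $L(\mathbb F_\infty)$. If $\N_\omega=M_n$, let $\tilde\N_\omega=M_n\otimes L^\infty[0,1]$, and let $\cc_0,\cc_1,\dots$ be independent Ginibre matrices: their entries are independent centered complex Gaussian variables of variance $1/n$. We obtain a tracial algebra $\tilde\N=\int^\oplus\tilde\N_\omega\,d\omega\supset\N$ and elements $\cc_i\in L^2(\tilde\N)$. For $b_i\in\N$, the vectors $b_i\cc_i$ are orthogonal and have norms $\|b_i\|_2$.

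Fix $\eta>0$, and for $y\in L^2(\tilde\N)$ put
$$
\Phi(y)=\tau\big(\eta^2(\eta^2+y^*y)^{-1}\big).
$$
Differentiation shows that $\Phi$ is $\eta^{-1}$-Lipschitz. Clearly $n_\eta\le2\Phi$ on $L^2(\N)$. The next lemma collects facts which are essentially known.

\begin{lem}\label{gauss}
\begin{enumerate}
\item If $x\in L^2(\N)$, $b_i\in\N$ and $\sum_{i\ge0}b_ib_i^*=t^2$ for a scalar $t\ge0$, then $\Phi(x+\sum_{i\ge0}b_i\cc_i)=\Phi(x+t\cc_0)$.
\item If $x\in L^2(\N)$ and $t>0$, then $\Phi(x+t\cc_0)\le(\eta/t)^{2/3}$.
\item For each $k$ there is a sequence of $k$-tuples $(c^j_1,\dots,c^j_k)$ in $L^2(\N)$ such that, as $j\to\infty$,
$$
\tau(ac_i^j)\to0,\qquad \tau((c_i^j)^*ac_l^j)\to\delta_{il}\,\tau(a),
$$
$$
\Phi\Big(x+\sum_{i=1}^kb_ic_i^j+t\cc_0\Big)\to\Phi\Big(x+\sum_{i=1}^kb_i\cc_i+t\cc_0\Big)
$$
for all $a,b_i\in\N$, $x\in L^2(\N)$ and $t\ge0$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\Phi$ is Lipschitz, we may assume that $x\in\N$.

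1. Let $w=\sum b_i\cc_i$. In a matrix fibre, the columns of $w$ are independent complex Gaussian vectors with covariance $t^2/n$, so $w$ has the law of $t\cc_0$. In a II$_1$ fibre, the $\cc_i$ form an $\N_\omega$-valued circular system \cite{spe}, with covariances $E(\cc_ia\cc_l^*)=E(\cc_i^*a\cc_l)=\delta_{il}\tau(a)$, where $E$ is the expectation onto $\N_\omega$. Hence the partial sums of $w$ are $\N_\omega$-valued circular and uniformly bounded, and $w$ is $\N_\omega$-valued circular with
$$
E(waw^*)=\tau(a)\sum b_ib_i^*=t^2\tau(a),\qquad E(w^*aw)=\sum\tau(b_i^*ab_i)=t^2\tau(a).
$$
So $w$ and $t\cc_0$ have the same joint distribution with $\N_\omega$.

2. Put $y=x+t\cc_0$, $\Theta=(\eta^2+y^*y)^{-1}$ and $\Theta'=(\eta^2+yy^*)^{-1}$. In a matrix fibre, the holomorphic derivative of $y\Theta$ with respect to the $(a,b)$ entry of $\cc_0$ is $t(1-y\Theta y^*)e_{ab}\Theta=t\eta^2\Theta'e_{ab}\Theta$. If $\tr$ is the normalized trace, Gaussian integration by parts gives
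$$
\mathbb E\,\tr(\cc_0^*y\Theta)=t\eta^2\,\mathbb E\,(\tr\,\Theta'\;\tr\,\Theta)=t\eta^2\,\mathbb E\,(\tr\,\Theta)^2 .
$$
In a II$_1$ fibre the same identity, without expectations, follows from the free integration by parts formula $\tau(\cc_0^*P)=(\tau\otimes\tau)(\partial_{\cc_0}P)$ of \cite{voi}: expand $\Theta$ in a Neumann series for large $\eta$, and continue analytically. Integrating over $\Omega$ and using the Cauchy-Schwarz inequality twice,
$$
t\eta^2\tau(\Theta)^2\le\tau(\cc_0^*y\Theta)\le\|y\Theta\|_2\le\tau(\Theta)^{1/2}.
$$
Since $\Phi(y)=\eta^2\tau(\Theta)$, the claim follows.

3. Let $\N_\omega$ be a II$_1$ factor. By Popa's theorem \cite{popa}, its ultrapower contains a Haar unitary $u$ free from $\N_\omega$. The algebras $u^m\N_\omega u^{-m}$ are free, so the ultrapower contains a circular $k$-tuple free from $\N_\omega$. Thus any finite set of joint $*$-moments of $(\cc_1,\dots,\cc_k)$ with $\N_\omega$ can be approximated with a $k$-tuple from the ball of radius $2$ of $\N_\omega$.

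Fix a countable family of measurable sections which is $2$-norm dense in each of these balls. Enumerate its $k$-tuples, and also the $*$-monomials in $k$ variables with coefficients in the family. Let $c^j(\omega)$ be the first tuple which gives the traces of the first $j$ monomials with error less than $1/j$. This choice is measurable. In each fibre, $x+\sum b_ic_i^j$ is uniformly bounded and converges in $*$-moments to $x+\sum b_i\cc_i$, and all these elements are free from $\cc_0$. The three limits therefore hold in each II$_1$ fibre.

On $\Omega_n$, with its normalized nonatomic measure, let $(c^j)_j$ be an independent sequence of $k$-tuples of independent Ginibre matrices. If $f$ is square integrable for their law, then $f(c^j)-\mathbb Ef$ is a bounded orthogonal sequence, so it tends weakly to zero. This gives the first two limits on $\Omega_n$. It also shows that $(x,b_1,\dots,b_k,c^j)$ converges in law to $(x,b_1,\dots,b_k,\cc_1,\dots,\cc_k)$, which gives the third. Dominated convergence finishes the proof.
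\end{proof}

We now choose infinitely many perturbations so that every linear combination of them is regularizing.

\begin{prop}\label{sequence}
Let $\eta,\kappa>0$. Let $F_1\subset F_2\subset\cdots$ be finite sets of pairs $(q,x)$ with $q\in\PP$ and $x\in q\A e$. Let $E_m\subset\A\cap L^2(\A)$ be finite dimensional real subspaces such that $q\in E_m$ whenever $(q,x)\in F_m$. Then there are columns $z_m\in L^2(\A)e$ with the following properties.
\begin{enumerate}
\item If $\xi_m\in E_m$, then $\|\sum_m\xi_mz_m\|_2\le2(\sum_m\|\xi_m\|_2^2)^{1/2}$, and the series converges when the right side is finite.
\item If $(q,x)\in F_k$, and $(s_m)_{m\ge k}$ is a real sequence of $\ell^2$-norm $s\in(0,1]$, then
$$
n_\eta\Big(x+\sum_{m\ge k}s_m\,qz_m\Big)\le2(\eta/s)^{2/3}+\kappa.
$$
\end{enumerate}
\end{prop}
\begin{proof}
For each $q$ which occurs, fix $v=(v_i)_{i\ge1}\in\VV$ with $vv^*=q$. Left multiplication by $v^*$ maps $qL^2(\A)e$ to $L^2(\N)$ and preserves absolute values, and $\sum v_i^*v_i=1$.

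Suppose that $z_1,\dots,z_{m-1}$ have been chosen. We claim that $z_m$ can be chosen so that
\begin{equation}\label{orth}
\|\xi z_m\|_2^2\le2\|\xi\|_2^2,\qquad |\langle\xi z_m,\xi'z_l\rangle|\le2^{-m-l}\|\xi\|_2\|\xi'\|_2
\end{equation}
for $\xi\in E_m$, $\xi'\in E_l$, $l<m$, and so that
\begin{equation}\label{step}
\Phi(y+\lambda v^*z_m+t\cc_0)\le\Phi\big(y+\sqrt{\lambda^2+t^2}\,\cc_0\big)+2^{-m-1}\kappa
\end{equation}
whenever $(q,x)\in F_m$, $y=v^*(x+\sum_{l<m}\lambda_lz_l)$, $\lambda,\lambda_l\in[-1,1]$ and $t\in[0,1]$.

By item 1 of Lemma \ref{gauss}, the two values of $\Phi$ in (\ref{step}) are equal if $v^*z_m$ is replaced by $\sum_{i\ge1}v_i^*\cc_i$. Choose $d$ so large that cutting this series at $i=d$ changes $\Phi$ by at most $2^{-m-2}\kappa$, for each of the finitely many $v$. Let $c^j$ be the $d$-tuples given by item 3 of the lemma, regarded as columns. They are bounded in $L^2$, so the functions $(y,\lambda,t)\mapsto\Phi(y+\lambda v^*c^j+t\cc_0)$ are equicontinuous, and they converge uniformly on our compact set of parameters. Hence (\ref{step}) holds for $z_m=c^j$ with $j$ large. Moreover $\xi c^j\to0$ weakly, and
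$$
\|\xi c^j\|_2^2\to\sum_{i\le d}\tau((\xi^*\xi)_{ii})\le\|\xi\|_2^2 .
$$
As the spaces $E_l$ are finite dimensional, (\ref{orth}) also holds for large $j$. This proves the claim.

By (\ref{orth}), $\|\sum\xi_mz_m\|_2^2\le2\sum\|\xi_m\|_2^2+(\sum2^{-m}\|\xi_m\|_2)^2$, which gives the first property. For the second, put $y_m=v^*(x+\sum_{l=k}^ms_lqz_l)$ and $t_m=(\sum_{l>m}s_l^2)^{1/2}$ for $m\ge k-1$. By (\ref{step}),
$$
\Phi(y_m+t_m\cc_0)\le\Phi(y_{m-1}+t_{m-1}\cc_0)+2^{-m-1}\kappa\qquad(m\ge k).
$$
The sequence $y_m$ has a limit $y_\infty$ by the first property. Adding these inequalities and using item 2 of the lemma,
$$
n_\eta(y_\infty)\le2\Phi(y_\infty)\le2\Phi(v^*x+s\cc_0)+\kappa\le2(\eta/s)^{2/3}+\kappa.\qedhere
$$
\end{proof}

\section{Cross sections in $\ho$}\label{s4}

\subsection{Almost isometric columns}

We keep the assumption that $\N$ is diffuse. Let $H=L^2(\A)\oplus L^2(\A)$, regarded as a real Hilbert space with norm $\|\cdot\|_H$, and let
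$$
X=\{(q,x): q\in\PP,\ x\in q\A e,\ \|x\|\le1\}\subset H.
$$
If $g=(q,x)\in X$, then $1\le\|g\|_H\le\sqrt2$ and $D(x)\le1$. We want to move $x$ to a column of defect zero, keeping $q$ fixed. We first do so approximately.

\begin{lem}\label{stage}
There is an absolute constant $C_0$ with the following property. For each $0<\delta\le1/2$ there is a map $T_\delta:X\to X$, of the form $T_\delta(q,x)=(q,x')$, which is $C_0\delta^{-16}$-Lipschitz and satisfies
$$
D(x')\le\delta,\qquad\|x'-x\|_2\le7D(x).
$$
\end{lem}
\begin{proof}
Put $R=4/\delta$, $\eta=\delta^4/200$ and $\epsilon=\delta\eta/(48R)=\delta^6/38400$. Choose an orthonormal basis $(\beta_m)_{m\ge1}$ of $H$ consisting of pairs of bounded operators. Let $P_m$ be the projection onto the span of $\beta_1,\dots,\beta_m$, with $P_0=0$, and let $Q_mg\in L^2(\A)$ be the first component of $P_mg$.

\smallskip\noindent\textit{The weights.} Let $\chi$ be the continuous function which is $1$ on $[0,\epsilon]$, is $0$ on $[2\epsilon,\infty)$, and is affine in between. For $g\in X$ define
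$$
\tilde a_m(g)=\langle g,\beta_m\rangle\,\chi(\|g-P_mg\|_H).
$$
The map $\tilde a:X\to\ell^2$ has Lipschitz constant at most $1+\sqrt2/\epsilon\le3/\epsilon$. If $m$ is the least index with $\|g-P_mg\|_H\le\epsilon$, then $m\ge1$ and $\|\tilde a(g)\|_{\ell^2}\ge\|g-P_{m-1}g\|_H>\epsilon$. Hence $a=\tilde a/\|\tilde a\|_{\ell^2}$ is a $3\epsilon^{-2}$-Lipschitz map into the unit sphere of $\ell^2$. Moreover, $a_m(g)\ne0$ only if $g$ belongs to
$$
X_m=\{g\in X:\|g-P_mg\|_H<2\epsilon\}.
$$

\smallskip\noindent\textit{The map.} Since $P_m(X_m)$ is totally bounded, there are finite sets $F_1\subset F_2\subset\cdots\subset X$ such that each point of $X_m$ is within $5\epsilon$ of $F_m$. Let $E_m$ be the real span of $Q_mH$ and of the first components of the elements of $F_m$. Take the columns $z_m$ of Proposition \ref{sequence}, with $2\eta$ in place of $\eta$ and with $\kappa=\delta^2/4$. For $g=(q,x)\in X$ put
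$$
A(g)=\sum_ma_m(g)\,(Q_mg)\,z_m,\qquad y=x+D(x)\,q\,[A(g)]_R,\qquad x'=\eta^{-1}[y]_\eta.
$$
Then $(q,x')\in X$. By the first property of the $z_m$, $\|A(g)\|_2\le2\sqrt2<3$, and $A$ has Lipschitz constant at most $2(3\sqrt2\,\epsilon^{-2}+1)\le11\epsilon^{-2}$. By Lemma \ref{basic} and the bound $\|[A(g)]_R\|\le R$, the map $g\mapsto x'$ has Lipschitz constant at most $\eta^{-1}(4+R+11\epsilon^{-2})$. This is bounded by an absolute multiple of $\delta^{-16}$.

We have $\|y-x\|_2\le3D(x)$, hence $D(y)\le4D(x)$. For $t\ge0$ the number $\min(t/\eta,1)$ lies between $t$ and $1$. Therefore
$$
\|x'-y\|_2\le D(y),\qquad D(x')\le D(y),\qquad D(x')^2\le n_\eta(y).
$$
In particular $\|x'-x\|_2\le7D(x)$, and $D(x')\le\delta$ if $D(x)\le\delta/4$.

\smallskip\noindent\textit{The defect.} It remains to prove that $n_\eta(y)\le\delta^2$ when $s=D(x)>\delta/4$. Let $k$ be the least index with $a_k(g)\ne0$. Then $g\in X_k$, so there is $(q_0,x_0)\in F_k$ within $5\epsilon$ of $g$. Put
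$$
A_0=\sum_{m\ge k}a_m(g)\,q_0z_m,\qquad y_0=x_0+sA_0,\qquad y_1=x_0+s[A_0]_R.
$$
For $m\ge k$, the element $Q_mg-q_0$ lies in $E_m$ and has $2$-norm at most $7\epsilon$. Hence $\|A(g)-A_0\|_2\le14\epsilon$. Since
$$
q[A(g)]_R-[A_0]_R=(q-q_0)[A(g)]_R+q_0([A(g)]_R-[A_0]_R),
$$
we get $\|y-y_1\|_2\le5\epsilon+5R\epsilon+14\epsilon\le24R\epsilon=\delta\eta/2$. Also $\|A_0\|_2\le2$, so the support of $|y_1-y_0|$ has trace at most $4/R^2=\delta^2/4$. We apply (\ref{count}) first with $\theta=\eta$, together with Chebyshev's inequality, and then with $\theta=0$. By the second property of the $z_m$,
$$
n_\eta(y)\le n_{2\eta}(y_1)+\frac{\delta^2}4\le n_{2\eta}(y_0)+\frac{\delta^2}2\le2\Big(\frac{8\eta}{\delta}\Big)^{2/3}+\frac{3\delta^2}4<\delta^2,
$$
because $2\cdot25^{-2/3}<1/4$.
\end{proof}

\begin{teo}\label{selection}
Let $\N$ be diffuse. There is a map $V:X\to\VV$ such that $V(q,x)V(q,x)^*=q$, $V(q,x)=x$ whenever $x\in\VV$, and
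$$
\|V(g)-V(g')\|_2\le C\,\|g-g'\|_H^{1/70}\qquad(g,g'\in X),
$$
where $C$ is an absolute constant.
\end{teo}
\begin{proof}
Let $\delta_0=\min(1/2,1/C_0)$, $\delta_{j+1}=\delta_j^2$, and $S_j=T_{\delta_j}\circ\cdots\circ T_{\delta_0}$. The Lipschitz constant of $S_j$ is at most $(\delta_0\cdots\delta_j)^{-17}\le\delta_j^{-34}$. The second component of $S_j(g)$ has defect at most $\delta_j$, so $\|S_{j+1}(g)-S_j(g)\|_H\le7\delta_j$. Hence $S_j(q,x)$ converges to a point $(q,V(q,x))$ of $X$, and it is within $14\delta_j$ of this point. The limit column has defect zero, so it belongs to $\VV$. Its range projection is under $q$ and has trace one, so it equals $q$. If $D(x)=0$, every $T_\delta$ fixes $(q,x)$.

Let $t=\|g-g'\|_H>0$. If $t\le\delta_0^{35}$, take the largest $j$ with $t\le\delta_j^{35}$. Then $\delta_j^{70}<t$, and
$$
\|V(g)-V(g')\|_2\le28\delta_j+\delta_j^{-34}t\le29\delta_j\le29\,t^{1/70}.
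$$
For larger $t$ use $\|V(g)-V(g')\|_2\le2$.
\end{proof}

\subsection{Cross sections and retractions}

We can now prove the main result. Put $\alpha_p=\frac1{70}\min(\frac p2,\frac2p)$.

\begin{teo}\label{section}
Let $\N\subset\M$, with $\N$ diffuse. There are a cross section $\sigma:\um/\un\to\um$ and a retraction $r:L^2(\N)\to\un$ such that, for all $1<p<\infty$,
$$
\|\sigma(x)-\sigma(y)\|_p\le C\rho_p(x,y)^{\alpha_p},\qquad\|r(a)-r(b)\|_p\le C\|a-b\|_p^{\alpha_p}
$$
for $x,y\in\um/\un$ and $a,b$ in the unit ball of $\N$. For $p=2$ the second inequality holds on all of $L^2(\N)$. The constant $C$ is absolute.
\end{teo}
\begin{proof}
By (\ref{pnorms}) it is enough to treat $p=2$. The retraction is $r(a)=V(e,[a]_1)$.

The right $\N$-module $L^2(\M)$ is separable, so there is an isometric module map $\iota:L^2(\M)\to L^2(\A)e$. If $u\in\um$, then $\tau(\iota(u)^*\iota(u)a)=\langle ua,u\rangle=\tau(a)$ for all $a\in\N$. Hence $\iota(u)\in\VV$. The projection $q=\iota(u)\iota(u)^*$ depends only on $\pi(u)$, and it is a $2$-Lipschitz function of $\pi(u)$. The element $w=\iota(u)^*V(q,0)$ is a unitary of $\N$, and $\iota(uw)=V(q,0)$. Therefore
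$$
\sigma(\pi(u))=\iota^{-1}(V(q,0))=uw
$$
is a well defined cross section, and the estimate follows from Theorem \ref{selection}.
\end{proof}

\begin{coro}\label{retract}
If $\N$ is diffuse, then $(x,w)\mapsto\sigma(x)w$ is a $\un$-equivariant homeomorphism of $\ho\times\un$ onto $\um$, H\"older in both directions. The spaces $\um$ and $\ho$ are contractible ANR's, and any two points of $\ho$ are joined by a path which is a H\"older function of its parameter and its endpoints.
\end{coro}
\begin{proof}
The inverse is $u\mapsto(\pi(u),\sigma(\pi(u))^*u)$. The algebra $\M$ is also diffuse, so there is a H\"older retraction $r:L^2(\M)\to\um$, and $\pi\circ r\circ\sigma$ is the identity of $\ho$. The paths are $t\mapsto\pi(r((1-t)\sigma(x)+t\sigma(y)))$.
\end{proof}

If only continuity is required, the ambient group can be arbitrary. In particular it can be the unitary group of a von Neumann algebra of any type with separable predual.

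\begin{coro}\label{polish}
Let $\N$ be diffuse, and let $K$ be a Polish group which contains $\un$ as a closed subgroup. Then $K\to K/\un$ has a continuous cross section.
\end{coro}
\begin{proof}
The quotient of $K\times L^2(\N)$ by the relation $(k,\xi)\sim(kw,\xi w)$, $w\in\un$, is a Banach bundle over the metrizable space $K/\un$. It is the usual bundle of an induced representation; addition is continuous because the element $w=k^{-1}k'$ relating two points of a coset depends continuously on them. By the theorem of Douady and dal Soglio-H\'erault \cite[Appendix C]{fd}, a Banach bundle over a paracompact space has a continuous section through each of its points. So for each $k_0\in K$ there is a continuous $f:K\to L^2(\N)$ with $f(kw)=f(k)w$ and $f(k_0)=1$. Replacing $f$ by $[f]_1$, we may assume that its values are contractions.

By the Lindel\"of property there is a sequence $f_i$ of such maps with $\inf_iD(f_i(k))=0$ for all $k$. The column $F=(2^{-i}f_i)_i$ is continuous. The kernel projection of $|F(k)|$ has trace at most $D(f_i(k))^2$ for every $i$, so it is zero. Thus the polar part $v(k)$ of $F(k)$ lies in $\VV$, and $v(kw)=v(k)w$. The maps $v_\eta=\eta^{-1}[F]_\eta$ are continuous, and the errors $\|v-v_\eta\|_2=D(v_\eta)$ are continuous functions which tend to zero pointwise as $\eta\to0$. Hence $v$ is continuous. The map $k\mapsto k\cdot v(k)^*V(v(k)v(k)^*,0)$ is constant on cosets and gives the cross section.
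\end{proof}

\subsection{The H\"older exponent}

We have made no attempt to optimize the number $1/70$. The factor $2/p$ in $\alpha_p$, however, is necessary, because winding numbers survive above that exponent.

\begin{prop}\label{winding}
Suppose that $p>2$ and $\beta>2/p$, or that $p=2$ and $\beta=1$. Then the loop $z\mapsto z1$, $|z|=1$, has no extension to the closed unit disc with values in $\um$ which is $\beta$-H\"older for the $p$-norm.
\end{prop}
\begin{proof}
Let $u$ be such an extension, and put $u(z)=z/|z|$ for $|z|>1$. Let $x$ be the convolution of $u$ with a smooth nonnegative mollifier at scale $\epsilon$. It is a norm smooth map with values in the unit ball of $\M$. Put $A=1-x^*x$ and $B=1-xx^*$. These are positive contractions with $\|A\|_p=\|B\|_p=O(\epsilon^\beta)$, and the first derivatives of $x$ have $p$-norm $O(\epsilon^{\beta-1})$.

Let $\Omega_j=\sum_{a+b=j}\tau(A^a\,dx^*\wedge B^b\,dx)$ and $\Omega_{-1}=0$. We have $dA=-dx^*x-x^*dx$ and $xA^bx^*=B^b-B^{b+1}$, and the sum $\sum_{a+b=j-1}\tau(A^ax^*dx\wedge A^bx^*dx)$ vanishes by antisymmetry. Therefore $d\,\tau(A^jx^*dx)=\Omega_j-\Omega_{j-1}$. By Stokes' theorem, for each $k$,
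$$
\int_{|z|\le2}\Omega_k=\sum_{j=0}^k\int_{|z|=2}\tau(A^jx^*dx)\longrightarrow2\pi i\qquad(\epsilon\to0).
$$

If $p>2$, take $k\ge p-2$ and $l=kp/(p-2)\ge p$. Then $2/p+k/l=1$ and $\|A\|_l^k=\|B\|_l^k\le\|A\|_p^{p-2}$. By H\"older's inequality $\Omega_k=O(\epsilon^{\beta p-2})$, a contradiction.

If $p=2$ and $u$ is Lipschitz, the derivatives of $x$ converge to those of $u$ in $L^2(\{|z|\le2\};L^2(\M))$, while the contractions $A$ and $B$ tend to zero strongly at each point. By dominated convergence $\int_{|z|\le2}\Omega_1\to0$, again a contradiction.
\end{proof}

\begin{coro}\label{nolip}
Let $p$ and $\beta$ be as above. No retraction of the unit ball of $\M$ onto $\um$ is $\beta$-H\"older for the $p$-norm. If $\N$ is the diagonal subalgebra $\M\oplus\M$ of $\M\otimes M_2$, no cross section of ${\cal U}_{\M\otimes M_2}/\un$ is $\beta$-H\"older for the $p$-metric.
\end{coro}
\begin{proof}
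For the first claim, restrict the retraction to the scalars. For the second, let $\sigma$ be such a cross section and consider the unitaries
$$
\gamma(z)=\frac1{1+|z|^2}\begin{pmatrix}2z&|z|^2-1\\1-|z|^2&2\bar z\end{pmatrix},\qquad|z|\le1.
$$
The map $\sigma(\pi(1))\,\sigma(\pi(\gamma(z)))^*\gamma(z)$ takes values in $\un$, is $\beta$-H\"older, and equals ${\rm diag}(z,\bar z)$ for $|z|=1$. Its first entry contradicts the proposition.
\end{proof}

\section{Topological structure of $\ho$}\label{s5}

We begin with the building blocks. The method used to separate the cubes follows that of \cite{dt}.

\begin{lem}\label{manifold}
Let $\M$ be diffuse. Let $G$ be either the trivial group, or the unitary group of a subalgebra $\N\ne\M$ which is diffuse or finite dimensional. Then $\pi:\um\to\um/G$ is a locally trivial principal bundle, and $\um/G$ is an $\ell^2$-manifold.
\end{lem}
\begin{proof}
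Local cross sections exist by Theorem \ref{section} if $\N$ is diffuse, and by Gleason's theorem \cite{gleason} on free actions of compact Lie groups otherwise. Thus $Y=\um/G$ is locally a retract of an open subset of the ANR $\um$, so it is an ANR. It is separable, and complete for the metric $\rho$ given by the $2$-norm distance between cosets. We check condition 1 of Remark \ref{top}.

Let $E$ be the trace preserving conditional expectation onto $\N$, with $\N=\mathbb C$ if $G$ is trivial. There is a sequence of hermitian contractions $h_j\in\ker E$ which tends weakly to zero and satisfies $\|h_j\|_2\ge\gamma$ for some $\gamma\in(0,1]$. Indeed, if $\N$ is diffuse, take a nonzero contraction $a\in\ker E$ and a Haar unitary $w\in\N$, and let $h_j$ be the larger in $2$-norm of the real and imaginary parts of $w^ja$. If $\N$ is finite dimensional, take a Haar unitary $w\in\M$ and $h_j=\frac12(1-E)({\rm Re}\,w^j)$ for large $j$.

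We claim that if $K\subset\um$ is compact and $t_0>0$, then for $j$ large enough
\begin{equation}\label{push}
\rho\big(\pi(u\exp(ith_j)),\pi(u')\big)\ge\gamma t/2\qquad(u,u'\in K,\ t_0\le t\le\gamma/10).
\end{equation}
If $\rho(\pi(u),\pi(u'))\ge2t$, this follows from the triangle inequality. Otherwise put $b=u'^*u$ and choose $w\in G$ with $\|b-w\|_2<2t$. Then $\|E(bh_j)\|_2=\|E((b-w)h_j)\|_2\le2t$, so
$$
(1-E)(b\exp(ith_j))=(1-E)b+itbh_j+\zeta,\qquad\|\zeta\|_2\le3t^2 .
$$
The left side of (\ref{push}) is at least the $2$-norm of this vector. Pairing with the unit vector $ibh_j/\|h_j\|_2$, this norm is at least
$$
\gamma t-3t^2-\gamma^{-1}|\langle b^*(1-E)b,h_j\rangle|.
$$
The last term tends to zero uniformly for $b$ in the compact set $K^*K$, and (\ref{push}) follows.

Now let maps $f_n:[0,1]^n\to Y$ and an open cover of $Y$ be given. Choose a continuous $\theta:Y\to(0,\gamma/10]$ such that, for every $y$, the closed ball with center $y$ and radius $\theta(y)$ lies in a member of the cover. Bundles over cubes are trivial, so $f_n$ has a continuous lift $\tilde f_n$. Put
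$$
\tilde g_n(z)=\tilde f_n(z)\exp(i\theta(f_n(z))h_{j_n}),\qquad g_n=\pi\circ\tilde g_n.
$$
Then $\rho(f_n(z),g_n(z))\le\theta(f_n(z))$. We choose $j_n$ inductively by (\ref{push}), with $K$ the union of the images of $\tilde f_n,\tilde g_1,\dots,\tilde g_{n-1}$, so that
$$
\rho(g_n(z),g_m(z'))\ge\gamma\,\theta(f_n(z))/2\qquad(m<n).
$$
The images of the $g_n$ are compact and disjoint. Suppose that $g_{n_k}(z_k)\to y$ with $n_k$ strictly increasing. Then $\theta(f_{n_k}(z_k))\to0$, hence $f_{n_k}(z_k)\to y$ and $\theta(y)=0$, which is impossible. So the images form a discrete family.
\end{proof}

Any $\N$ decomposes as $\N=\N_0\oplus\bigoplus_{i\in I}\N_i$, where $\N_0$ is diffuse or zero, $I$ is at most countable, and $\N_i\simeq M_{n_i}$.

\begin{teo}\label{type}
Let $\M$ be diffuse. Then $\um$ is homeomorphic to $\ell^2$. If $\N\ne\M$ is a von Neumann subalgebra, decomposed as above, then for every $1<p<\infty$ there is a homeomorphism
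$$
(\ho,d_{\ho,p})\cong\ell^2\times\prod_{i\in I}\Gr_{n_i}.
$$
Moreover, the following hold.
\begin{enumerate}
\item The map $\pi$ has a continuous cross section if and only if $\ho$ is contractible, if and only if $\N$ is diffuse.
\item The map $\pi$ is locally trivial if and only if $\ho$ is an $\ell^2$-manifold, if and only if $I$ is finite.
\item When $I$ is finite, the unordered list $(n_i)$ is a complete topological invariant of $\ho$.
\end{enumerate}
\end{teo}
\begin{proof}
By Lemma \ref{manifold} and Corollary \ref{retract}, $\um$ is a contractible $\ell^2$-manifold, and so is $\ho$ if $\N$ is diffuse. Both are then homeomorphic to $\ell^2$ by Henderson's theorem. If $\N\simeq M_n$, then $\ho$ is an $\ell^2$-manifold which is the base of a principal $U(n)$-bundle with contractible total space. It is therefore homotopy equivalent to $\Gr_n$ \cite{dold}, hence homeomorphic to $\Gr_n$ and to $\ell^2\times\Gr_n$.

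In general, let $e_i$ be the unit of $\N_i$, and put $\M_i=e_i\M e_i$ and ${\cal L}=\N_0\oplus\bigoplus_i\M_i$. The algebras $\M_i$ and ${\cal L}$ are diffuse, and $\N\subset{\cal L}\subset\M$. Corollary \ref{retract} applied to ${\cal L}$ gives a $\un$-equivariant homeomorphism
$$
\um\cong\um/{\cal U}_{\cal L}\times{\cal U}_{\N_0}\times\prod_{i\in I}{\cal U}_{\M_i}.
$$
Passing to the quotient,
$$
\ho\cong\um/{\cal U}_{\cal L}\times\prod_{i\in I}{\cal U}_{\M_i}/{\cal U}_{\N_i}.
$$
The first factor is $\ell^2$ or a point, and it can be a point only if $I\ne\emptyset$. The cases already treated give the formula.

If $I$ is finite, these decompositions and Lemma \ref{manifold} show that $\pi$ is locally trivial and that $\ho$ is a manifold. If $I$ is infinite, each nonempty open subset of the product contains a copy of some $\Gr_{n_i}$ which is a retract of the whole product. Then $\ho$ is not locally contractible, so it is not a manifold and $\pi$ has no local cross sections. This proves 2.

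A global cross section makes $\ho$ a retract of $\um$, hence contractible, and contractibility forces $I=\emptyset$. Together with Theorem \ref{section} this proves 1. Finally, if $I$ is finite, the rank of the homotopy group $\pi_{2k}(\ho)$ is the number of indices with $n_i\ge k$, which proves 3.
\end{proof}

\subsection{Examples}

\subsubsection{Subfactors and subalgebras of the center}

If $\N$ is a proper II$_1$ subfactor of a II$_1$ factor $\M$, of any index, or a maximal abelian subalgebra of $\M$, then $\ho\cong\ell^2$ and $\pi$ is a trivial bundle. In particular, the results of \cite[Section 2]{al} on the strong topology of the orbit of the Jones projection hold without the scaling hypothesis. If $\N\ne\M$ is a subalgebra of the center of a diffuse algebra $\M$, one of the examples of \cite{acl}, then $\ho$ is the product of $\ell^2$ and one projective space $\Gr_1$ for each minimal projection of $\N$.

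\subsubsection{Orbits of projections}

Let $\M$ be a II$_1$ factor and $q_0\ne0,1$ a projection. Its unitary orbit is $\um/\un$ with $\N=\{q_0\}'\cap\M$, which is diffuse. If $E$ is the expectation onto $\N$, then
$$
\rho_2(\pi(u),\pi(1))^2=2-2\tau(|E(u)|)\le2\|u-E(u)\|_2^2=2\|uq_0u^*-q_0\|_2^2 .
$$
Hence the set of projections of trace $\tau(q_0)$, with the $2$-norm, is homeomorphic to $\ell^2$. One can choose unitaries $u_q$ with $u_qq_0u_q^*=q$ and $\|u_q-u_{q'}\|_2\le C\|q-q'\|_2^{1/70}$, where $C$ is absolute.

\subsubsection{Approximately inner automorphisms}

Let $\M$ be a II$_1$ factor and $(a_k)_{k\ge1}$ a $2$-norm dense sequence in its unit ball. The automorphism group of $\M$ is a Polish group, whose topology is given by the metric
$$
\dist(\alpha,\beta)=\Big(\sum_k2^{-k}\|\alpha(a_k)-\beta(a_k)\|_2^2\Big)^{1/2}.
$$
Let $G$ be the closure of the inner automorphisms. We recall from \cite{connes} that the inner automorphisms form a closed subgroup exactly when $\M$ fails property $\Gamma$, and that when $\M$ has property $\Gamma$ the relative commutant of $\M$ in its ultrapower is diffuse. Contractibility of $G$ is known for McDuff factors \cite{pt,ozawa}. The proof below glues unitaries along central projections, a device familiar from the work on uniform property $\Gamma$ \cite{cetww}.

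\begin{teo}\label{gamma}
If $\M$ has property $\Gamma$, then $G$ is homeomorphic to $\ell^2$. Otherwise $G$ is homeomorphic to $\Gr_1$. In particular the automorphism group of the hyperfinite II$_1$ factor is homeomorphic to $\ell^2$.
\end{teo}
\begin{proof}
Without property $\Gamma$, the map $\um/\mathbb T\to G$ is a continuous bijective homomorphism of Polish groups. So it is a homeomorphism, and Theorem \ref{type} applies with $\N=\mathbb C$.

Assume property $\Gamma$. There is a central sequence $0\le h_n\le1$ whose distributions tend to Lebesgue measure. A central sequence in a factor is asymptotically independent of any fixed element. Passing to a subsequence, we may assume that $(h_n,h_{n+1})$ converges in distribution to a commuting pair of independent uniform variables. Concatenate, for $n=1,2,\dots$, the paths
$$
\exp(2\pi i(h_n+\theta h_{n+1})),\qquad\exp(2\pi i((1-\theta)h_n+h_{n+1})),\qquad0\le\theta\le1.
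$$
We get a continuous path of unitaries $w_s$, $s\ge1$, which is asymptotically central and asymptotically Haar distributed as $s\to\infty$.

On $Y=G\times[1,\infty)$ choose a countable locally finite partition of unity $(\lambda_m)$, and unitaries $u_m$, such that $\dist(\Ad u_m,\alpha)<1/t$ whenever $\lambda_m(\alpha,t)\ne0$. For $y\in Y$, divide the circle into consecutive arcs $J_m(y)$ of normalized lengths $\lambda_m(y)$, starting at $1$. Let $f_{m,y,s}$ be the moving average of the indicator function of $J_m(y)$ over centered arcs of length $1/s$. Then
$$
x(y,s)=\sum_mu_m\,f_{m,y,s}(w_s)
$$
is a continuous map into $L^2(\M)$.

Let $y_j=(\alpha_j,t_j)\to y=(\alpha,t)$ and $s_j\to\infty$, and put $x_j=x(y_j,s_j)$. In any ultrapower of $\M$, the sequence $w_{s_j}$ defines a Haar unitary $w$ commuting with $\M$, and $x_j$ defines the element $\sum u_mp_m$, where $p_m=1_{J_m(y)}(w)$. This element is unitary. Since $\M$ is a factor, $\tau(ap_m)=\tau(a)\lambda_m(y)$ for $a\in\M$. Hence $D(x_j)\to0$ and
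$$
\sum_k2^{-k}\|x_ja_k-\alpha_j(a_k)x_j\|_2^2\longrightarrow\sum_m\lambda_m(y)\,\dist(\Ad u_m,\alpha)^2<t^{-2}.
$$
It follows that each point of $Y$ has a neighborhood on which, for all $s$ beyond a fixed threshold, $x=x((\alpha,t),s)$ satisfies
\begin{equation}\label{almost}
D(x)<1/t,\qquad\sum_k2^{-k}\|xa_k-\alpha(a_k)x\|_2^2<t^{-2}.
\end{equation}
Averaging the thresholds with a partition of unity, we find a continuous function $s(y)$ such that $x=x(y,s(y))$ satisfies (\ref{almost}) on all of $Y$.

Put $u(y)=r(x(y,s(y)))$, where $r:L^2(\M)\to\um$ is the retraction of Theorem \ref{section}. As $D$ is the distance to $\um$, we have $\|u-x\|_2\le t^{-1}+Ct^{-1/70}$. So by (\ref{almost}),
$$
\dist(\Ad u(\alpha,t),\alpha)\le3t^{-1}+2Ct^{-1/70}.
$$
Thus $\Ad u(\alpha,t)$, $T\le t\le\infty$, is a homotopy from a map which factors through $\um$ to the identity of $G$, and its tracks are uniformly small when $T$ is large. Since $\um$ is a contractible ANR, $G$ is contractible, and it is an ANR by Hanner's theorem. It contains tori of every dimension, so it is not a finite dimensional Lie group. By items 3 and 2 of Remark \ref{top}, $G\cong\ell^2$. The last assertion holds because the hyperfinite factor has property $\Gamma$ and all its automorphisms are approximately inner.
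\end{proof}

\end{document}
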